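\documentclass{amsart}
\usepackage{amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\sq}{\mathrm{sq}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\var}{var}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\title{Adams differentials on the $D_1$ family and other $\Sq^0$-families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $d_2(D_1(n))=h_0\Sq^1D_1(n-1)$ is nonzero for all $n\geq 2$ in the Adams spectral sequence at the prime $2$. This extends the differential of Isaksen and Xu on $D_1$ to an infinite family. We also prove that, in every filtration, the Adams $E_2$-page splits as a tensor product across long gaps in the binary expansion of the internal degree. It follows that $\Sq^0$ is eventually an isomorphism, as H\hspace{0pt}ung conjectured, and that Adams differentials of each fixed length stabilize along every $\Sq^0$-family. We deduce the New Doomsday Conjecture for every family on which some $\Sq^i$ with $i>0$ is always nonzero.
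\end{abstract}

\maketitle

\section{Introduction}

A basic problem about the Adams spectral sequence is to understand its differentials in infinite families. Write $\Ext^{s,t}$ for its $E_2$-page at the prime $2$, and $\Sq^i\colon\Ext^{s,t}\to\Ext^{s+i,2t}$ for the algebraic Steenrod operations. A class $x$ generates the \emph{family} $x_n=(\Sq^0)^nx$. A family is \emph{nonzero} if all of its members are nonzero.

Isaksen and Xu \cite{IX} used motivic methods to prove that $d_2(D_1)=h_0^2h_3g_2$, where $D_1$ is the generator of $\Ext^{5,57}$. Wang and Xu \cite{WX} then finished the 51-stem, and stemwise computations were carried to dimension 90 in \cite{IWX}. The class $D_1$ begins a family of indecomposable elements $D_1(n)$ in the stems $57\cdot 2^n-5$ \cite{Ch}. No stemwise computation can reach more than a few of them.

Minami's New Doomsday Conjecture \cite{Mi} predicts that only finitely many members of a nonzero family survive. It holds in filtration 1 by Adams \cite{Ad} and in filtration 2 by Hill, Hopkins and Ravenel \cite{HHR}. Burklund and Xu \cite{BX} proved it for $h_n^3$. They also proposed a uniform version, in which $d_r(x_n)=c\cdot b_n\neq0$ for large $n$, with $r$ and $c$ fixed and $b_n$ a family.

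Bruner's formula \cite[Chapter VI]{BMMS} gives
\begin{equation}\label{eq:bruner}
d_2(\Sq^0x)=(t+1)\,h_0\Sq^1x \qquad\text{for $x\in\Ext^{s,t}$ with $s\geq1$.}
\end{equation}
The difficulty is to show that such targets are nonzero, since $\Ext^{s,*}$ is completely known only for $s\leq5$. Li and Li \cite{LL} recently did this for the family $e_n$, whose targets have filtration 6. The targets for $D_1(n)$ have filtration 7.

\begin{thm}\label{thm:D1}
For all $n\geq2$, we have $d_2(D_1(n))=h_0\Sq^1D_1(n-1)\neq0$.
\end{thm}

Together with \cite{IX} and \eqref{eq:bruner}, this shows that $d_2(D_1(n))$ is nonzero exactly when $n\neq1$. The nonvanishing for large $n$ is an instance of a general phenomenon. Let $\alpha(t)$ be the number of ones in the binary expansion of $t$.

\begin{thm}\label{thm:gap}
Let $s\geq1$ and $0\leq u<2^m$. The map
\[
\bigoplus_{s'+s''=s}\Ext^{s',u}\otimes\Ext^{s'',t}\longrightarrow\Ext^{s,u+2^mt},
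\qquad c\otimes y\longmapsto c\cdot(\Sq^0)^my,
\]
is an isomorphism if $2^{2s-1}$ divides $t$. It is injective if $s\geq2$ and $2^{2s-3}$ divides $t$. Moreover, $\Ext^{s,t}=0$ whenever $\alpha(t)>2s$.
\end{thm}

The next result proves Hung's conjecture \cite[Conjecture 2.1]{Ha} and answers the three questions in the introduction of \cite{Pa}.

\begin{cor}\label{cor:finite}
Fix $s\geq2$.
\begin{enumerate}
\item On $\Ext^{s,*}$, the operation $\Sq^0$ is injective on the image of $(\Sq^0)^{2s-3}$.
\item $\Ext^{s,*}$ is spanned by products of members of finitely many families.
\item The dimension of $\Ext^{s,t}$ is bounded independently of $t$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), take $u=0$ and $m=1$. Now suppose that $T\geq2^{4s^2}$ and $\Ext^{s,T}\neq0$. Since $\alpha(T)\leq2s$, we can write $T=u+2^mt$ with $m\geq1$, $0\leq u<2^m$, and $t$ a positive multiple of $2^{2s-1}$. If $u=0$, then $(\Sq^0)^m$ identifies $\Ext^{s,T}$ with a group of smaller internal degree. Otherwise $\Ext^{s,T}$ is a sum of fewer than $s$ tensor products of groups of smaller filtration. Induction gives (2) and (3).
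\end{proof}

\begin{cor}\label{cor:d2}
Let $x$ have filtration $s\geq1$, and let $n\geq2s+2$. Then $d_2(x_n)$ is nonzero if and only if $\Sq^1x_{n-1}$ is nonzero.
\end{cor}

\begin{proof}
By \eqref{eq:bruner}, $d_2(x_n)=h_0\Sq^0y$, where $y=\Sq^1x_{n-2}$. The internal degree of $y$ is divisible by $2^{2s+1}$. Apply Theorem \ref{thm:gap} in filtration $s+2$ with $u=m=1$.
\end{proof}

For example, $\Sq^1D_3(n)=K_n$ and $\Sq^1p'_n=T_n$ (see \cite{BX}), and these classes are nonzero \cite{Ch}. So the New Doomsday Conjecture holds for the families $D_3(n)$ and $p'_n$. Our last result treats differentials of every length.

\begin{thm}\label{thm:stable}
Let $x_n$ be a nonzero family of positive filtration. Exactly one of the following holds.
\begin{enumerate}
\item There are an integer $r\geq2$, finitely many classes $c_k\in\Ext^{*,r-1}$, and families $b_{k,n}$ such that $d_r(x_n)=\sum_kc_kb_{k,n}\neq0$ for all large $n$.
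\item For each $r$, the class $x_n$ survives to $E_r$ for all large $n$.
\end{enumerate}
If the family $\Sq^ix_n$ is nonzero for some $i>0$, then (1) holds with $r\leq i+1$. In that case only finitely many $x_n$ survive.
\end{thm}

\begin{rem}
We do not prove the full New Doomsday Conjecture. It would follow if alternative (2) never occurred. Theorem \ref{thm:stable} confines that alternative to families that are eventually annihilated by every $\Sq^i$ with $i>0$. The Kervaire family $h_n^2$ is one of these, and we do not know which alternative holds for it. We also leave open Kuhn's conjecture that $\Ext^{s,t}=0$ for $\alpha(t)>s$, and Hung's guess that the exponent in Corollary \ref{cor:finite}(1) can be $s-2$ \cite{Ha}.
\end{rem}

The proof of Theorem \ref{thm:gap} iterates the Cartan--Eilenberg construction that is used once in \cite{BX} and \cite{LL}. Palmieri's Bockstein spectral sequence \cite{Pa} is an earlier approach to $\Sq^0$ in the same spirit. The new ingredient is an estimate in terms of strict polynomial functors. Theorem \ref{thm:stable} uses Lurie's spherical Witt vectors \cite{Lu}. Theorem \ref{thm:D1} needs a separate argument in the May spectral sequence, which covers all $n\geq2$ at once.

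\section{The splitting}

Let $A$ be the Steenrod algebra, and let $E$ be the exterior subalgebra on the Milnor primitives $Q_i$. Modules are graded and bounded below. The doubling functor $\Phi$ induces $\Sq^0$ on $\Ext$. Its left adjoint takes $M$ to the even part of $\F\otimes_EM$, with degrees halved. Let $L$ be the left derived functor of this adjoint. Then $L\Sigma^2=\Sigma L$, and
\begin{equation}\label{eq:adj}
\Ext_A^s(Y,\Sigma^{2t}\F)=\Ext_A^s(LY,\Sigma^t\F)
\end{equation}
for every complex $Y$ in nonnegative homological degrees.

Let $V\subset H^*(\mathbb{R}P^\infty)$ be the span of the classes $x^{2^i}$. The submodule $V'$ spanned by those with $i\geq1$ is $\Phi V$. The Milnor coaction makes $V$ a limit of finite-dimensional representations of the group scheme $\operatorname{Spec}A_*$. Hence a homogeneous strict polynomial functor $F$ of degree $d$ \cite{FS} gives an $A$-module $F(V)$, concentrated in degrees at least $d$. Write
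\[
F(\F x\oplus W)=\bigoplus_{\ell=0}^dF_\ell(W),
\]
where $F_\ell$ is the part of weight $\ell$ in $x$. It has degree $d-\ell$ in $W$. The action of $A$ does not increase $\ell$, so $F(V)$ is filtered with quotients $\Sigma^\ell F_\ell(V')=\Sigma^\ell\Phi F_\ell(V)$.

The following lemma is the main step.

\begin{lem}\label{lem:step}
Let $F$ be simple of degree $d$. Then $H_kL(\Sigma^jF(V))$ has a finite filtration with quotients $\Sigma^{j'}F'(V)$, where $F'$ has degree $d'$ and one of the following holds.
\begin{enumerate}
\item[(I)] $2j'=j+\ell-k$ and $d'=d+k-\ell$, where $0\leq\ell\leq d$ and $k+\ell>0$.
\item[(II)] $2j'=j-k$ and $d'=d/2+k$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $Q_ix=x^{2^{i+1}}$ and $Q_iV'=0$. Thus $Q\mapsto Qx$ identifies the span of the $Q_i$, with its adjoint action, with $\Sigma^{-1}V'$. The $A$-module $\Tor^E_k(\F,M)$ is therefore the homology of the Koszul complex $\Gamma^k(\Sigma^{-1}V')\otimes M$. If $M=\Sigma^j\Phi N$, then the differential vanishes, and
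\begin{equation}\label{eq:twist}
H_kL(\Sigma^j\Phi N)=
\begin{cases}
\Sigma^{(j-k)/2}\Gamma^k(V)\otimes N&\text{if $j-k$ is even,}\\
0&\text{otherwise.}
\end{cases}
\end{equation}
If $F$ is a Frobenius twist, then $F(V)=\Phi F''(V)$ with $F''$ of degree $d/2$. This gives (II), and it includes the case $d=0$.

Suppose that $F$ is not a Frobenius twist. The Koszul complex is the direct sum of the vector spaces $\Gamma^k(V')\otimes F_\ell(V')$. Its differential lowers both $k$ and $\ell$ by one and is natural in $V'$. Hence it preserves $\ell-k$, and the filtration by $\ell-k$ passes to homology. The quotients are $\Sigma^{j+\ell-k}F'(V')=\Sigma^{j+\ell-k}\Phi F'(V)$, where $F'$ is a subquotient of $\Gamma^k\otimes F_\ell$. This gives (I), once we exclude $k=\ell=0$.

In that case $F'$ is the cokernel of the natural map $W\otimes F_1(W)\to F(W)$. The Lie algebra action of any rank one endomorphism of $W$ factors through this map. If the map were zero, then $\mathfrak{gl}(W)$ would act trivially on $F(W)$ for all $W$, and $F$ would be a Frobenius twist. Since $F$ is simple, the map is onto.
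\end{proof}

A \emph{block of type $(p,j,d)$} is a module $\Sigma^jF(V)$ placed in homological degree $p$, where $F$ has degree $d$. It is \emph{admissible} if $d\leq p$ and $j+d\geq0$, and \emph{positive} if also $j+d>0$. Its \emph{height} is
\[
\psi=2p-d-j_+,\qquad j_+=\max(j,0).
\]
Thus $\psi\leq2p$, and $\psi\leq2p-1$ for a positive block.

A complex is \emph{built from} a class of blocks if, for every $N$, it is a finite iterated extension in the derived category of such blocks and of complexes with no homology in degrees at most $N$. The functor $L$ preserves extensions and connectivity.

\begin{lem}\label{lem:height}
Let $B$ be an admissible block of type $(p,j,d)$, and let $\epsilon\in\{0,1\}$. Then $L\Sigma^{-\epsilon}B$ is built from admissible blocks. Each has height greater than that of $B$, except that blocks of the same type as $B$ may occur when $\epsilon=j=d=0$. If $B$ is positive and $\epsilon=0$, then these blocks are positive.
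\end{lem}

\begin{proof}
We may assume that $F$ is simple. Apply Lemma \ref{lem:step} with $j-\epsilon$ in place of $j$. The new blocks have types $(p+k,j',d')$ with $d'\leq d+k$. The integer $2(j'+d')$ equals $j+d-\epsilon+d'$ in case (I) and $j+d-\epsilon+k$ in case (II). This proves admissibility and positivity.

In case (I), we have $2j'_+\leq j_++\ell$. So the height grows by
\[
k+\ell+j_+-j'_+\geq k+(\ell+j_+)/2>0.
\]
In case (II), we have $2j'_+\leq j_+$, and the height grows by at least $k+(d+j_+)/2$. This vanishes only if $k=d=j=0$. Then $\epsilon=0$ because $j'$ is an integer.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Let $X=L^m\Sigma^{-u}\F$. It is obtained from $\F$ by applying the functors $L\Sigma^{-\epsilon}$, where $\epsilon$ runs through the binary digits of $u$. By Lemma \ref{lem:height}, it is built from admissible blocks of height at least $\alpha(u)$. Moreover, each block has type $(0,0,0)$ or has height at least 1. Since $\Ext^{s,u}=\Ext^s_A(X,\F)$, this group vanishes when $2s<\alpha(u)$. That proves the last assertion.

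Now compute $X$ from a minimal free resolution of $\Sigma^{-u}\F$. The result is a complex of free modules, with a generator in degree $i$ for each generator of the resolution in degree $2^mi$. Because $u<2^m$, it is concentrated in nonnegative internal degrees. Let $Z$ be the subcomplex in positive internal degrees. The quotient $X/Z$ has zero differential and is dual to $\Ext^{*,u}$. The components of $X\to X/Z$ are adjoint to a basis of $\Ext^{*,u}$. Therefore the map in the theorem is
\[
\Ext^s_A(X/Z,\Sigma^t\F)\longrightarrow\Ext^s_A(X,\Sigma^t\F).
\]

We claim that $LZ$ is built from positive blocks of height at least 2. Passing to positive internal degrees is exact, so we may consider one block of $X$ at a time. A positive block has height at least 1, and Lemma \ref{lem:height} applies to it. For a block with $j=-d$, the part in positive internal degrees is filtered by the modules $\Sigma^{\ell-d}\Phi F_\ell(V)$ with $\ell<d$. By \eqref{eq:twist}, these contribute blocks of type $(p+k,-e/2,e)$, where $e=k+d-\ell$ is even and positive. Such a block is positive, and its height is $2(p-d+\ell)+e\geq2$. This proves the claim.

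For $g\geq1$, Lemma \ref{lem:height} now shows that $L^gZ$ is built from positive blocks of height at least $g+1$. They satisfy $2p\geq g+2$. By \eqref{eq:adj}, we have $\Ext_A^q(Z,\Sigma^t\F)=0$ whenever $2^g$ divides $t$ and $2q\leq g+1$. For $g=2s-1$, this holds for all $q\leq s$. For $g=2s-3$, it holds for all $q\leq s-1$. The long exact sequence finishes the proof.
\end{proof}

\begin{rem}
The relations $h_0h_1=0$ and $h_0h_2^2=0$ show that the exponent for injectivity is best possible when $s=2$ and $s=3$. The indecomposable class $D_3\in\Ext^{4,65}$ shows that the exponent for bijectivity cannot be lowered to $2s-3$.
\end{rem}

\section{The limiting spectral sequence}

Let $H=H\F$ and $H^\bullet=H^{\wedge(\bullet+1)}$. The Adams spectral sequence is the Bousfield--Kan spectral sequence of $H^\bullet$. Let $C^\bullet=\pi_*H^\bullet$, and let $P^\bullet$ be the colimit of $C^\bullet$ along the Frobenius map. Its cohomology is
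\[
\mathcal{E}^{s,t}=\operatorname*{colim}_{\Sq^0}\Ext^{s,2^nt},\qquad t\in\Z[1/2].
\]
By Theorem \ref{thm:gap}, these colimits stabilize, so they are finite. We identify a family with its class in $\mathcal{E}$.

For a perfect $\F$-algebra $K$, there is a connective 2-complete $E_\infty$-ring $\mathbb{S}_K$ with $\mathbb{S}_K\wedge H=HK$. For every connective 2-complete $E_\infty$-ring $B$, the space of $E_\infty$-maps $\mathbb{S}_K\to B$ is equivalent to the set of ring maps $K\to\pi_0B/2$ \cite[Example 5.2.7]{Lu}. Put $W^\bullet=\mathbb{S}_{P^\bullet}$. The \emph{limiting spectral sequence} is the Bousfield--Kan spectral sequence of $W^\bullet\wedge H^\bullet$. Row $j$ of its $E_2$-page is $\mathcal{E}\otimes\Ext^{*,j}$, and $d_r$ raises the row by $r-1$.

The next lemma is a multiplicative form of James periodicity.

\begin{lem}\label{lem:shear}
For each $r\geq1$, there is a $c$ such that the cosimplicial spectra
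\[
B^\bullet(N)=\Sigma^{-N}\tau_{[N,N+r)}H^\bullet,\qquad N\in2^c\Z,
\]
form a cosimplicial graded $E_\infty$-ring, inducing the usual product on homotopy groups.
\end{lem}

\begin{proof}
Let $\Pic$ be the Picard space of 2-local spectra. The functor $J\mapsto\tau_{[0,r)}(J\wedge H^\bullet)$ is lax symmetric monoidal on $\Pic$. It takes values in cosimplicial spectra with homotopy in $[0,r)$, whose mapping spaces are $(r-1)$-truncated. So it factors, with its lax symmetric monoidal structure, through $\tau_{\leq r}\Pic$.

It remains to find an infinite loop map $\Z\to\tau_{\leq r}\Pic$ that sends $1$ to $S^{-2^c}$. The successive obstructions lie in $H^{i+1}(H\Z;\pi_i\Pic)$ for $1\leq i\leq r$, and they are additive in the map. The first group is killed by 2. For $i\geq2$, the group $\pi_i\Pic$ is a finite 2-group. Multiplying by a power of 2 at each stage removes the obstructions.
\end{proof}

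\begin{thm}\label{thm:limit}
Let $x\in\mathcal{E}^{s,t}$ be nonzero, with $t>0$. Suppose that $x$ survives to $E_r$ in the limiting spectral sequence. Then $d_r(x)$ is represented by a sum $\sum_kb_k\otimes c_k$ with $b_k\in\mathcal{E}^{*,t}$ and $c_k\in\Ext^{*,r-1}$. For all large $n$, the class $x_n$ survives to the Adams $E_r$-page, and $d_r(x_n)=\sum_kc_kb_{k,n}$. This is nonzero if and only if $d_r(x)$ is nonzero.
\end{thm}

\begin{proof}
Choose a nonprincipal ultrafilter $\mathcal{U}$ on the natural numbers, and put
\[
B^\bullet=\operatorname*{colim}_{U\in\mathcal{U}}\ \bigoplus_{w}\ \prod_{n\in U}B^\bullet(2^nw).
\]
The sum runs over the $w\in\Z[1/2]$ such that $2^nw\in2^c\Z$ for all $n\in U$. By Lemma \ref{lem:shear}, this is a cosimplicial $E_\infty$-algebra over $B^\bullet(0)=\tau_{<r}H^\bullet$. For $0\leq j<r$, we have
\[
\pi_jB^\bullet=\bigoplus_{w\in\Z[1/2]}\prod\nolimits_{\mathcal{U}}C^\bullet_{2^nw+j},
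\]
where $\prod_{\mathcal U}$ is the ultraproduct. Each $B^k$ is connective, and it is 2-complete because it has finitely many homotopy groups, all killed by 2.

The rule $y\mapsto(y^{2^n})_n$ defines a map of cosimplicial rings $P^\bullet\to\pi_0B^\bullet$. It lifts to a map $W^\bullet\to B^\bullet$, and so gives a map
\[
W^\bullet\wedge\tau_{<r}H^\bullet\longrightarrow B^\bullet.
\]
On row $j$ of the $E_2$-page, this is the direct sum over $w$ of the maps
\[
\mathcal{E}^{*,w}\otimes\Ext^{*,j}\longrightarrow\prod\nolimits_{\mathcal U}\Ext^{*,2^nw+j},
\qquad b\otimes c\longmapsto(cb_n)_n.
\]
In each filtration, Theorem \ref{thm:gap} identifies $\Ext^{*,2^nw+j}$ with the finite group on the left for all large $n$. An ultrapower of a finite group is the group itself. Hence we have an isomorphism of spectral sequences from $E_2$ onward.

The pages of a Bousfield--Kan spectral sequence commute with sums, products, and filtered colimits. The maps $H^\bullet\leftarrow\tau_{\geq N}H^\bullet\to\tau_{[N,N+r)}H^\bullet$ identify the differentials $d_2,\dots,d_r$ on row $N$. Finally, $x_n$ is not hit by an Adams differential for large $n$. Indeed, its possible sources lie in internal degrees $2^nt-j$ with $0<j<s$, and $\alpha(2^nt-j)>2s$ for large $n$.

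Thus the conclusion holds for a set of $n$ that belongs to $\mathcal U$. The limiting spectral sequence does not depend on $\mathcal U$, and $\mathcal U$ was arbitrary. So the conclusion holds for all large $n$.
\end{proof}

For a cosimplicial perfect algebra $K^\bullet$, the topological operation $\Sq^i\colon H\to\Sigma^iH$ induces an operation $\sq^i$ on $H^*(K^\bullet)=\pi_{-*}\Tot(\mathbb{S}_{K^\bullet}\wedge H)$. We compare it with the algebraic operation.

\begin{lem}\label{lem:ops}
For cosimplicial perfect $\F$-algebras, $\Sq^i=\Sq^0\sq^i$ in positive degrees. For any cosimplicial commutative $\F$-algebra $K^\bullet$, the operation $\Sq^1$ in positive degrees is the connecting map for the Witt vector sequence
\[
0\to K^\bullet\xrightarrow{\mathsf{V}}W_2(K^\bullet)\to K^\bullet\to0.
\]
\end{lem}

\begin{proof}
The universal class of degree $s$ is the fundamental class $\iota$ in the cohomology of the ring of functions on $K(\mathbb{G}_a,s)$, or of its perfection. By Priddy \cite{Pr}, this cohomology is polynomial on the classes $\Sq^I(\Sq^0)^j\iota$. Here $I$ is admissible of excess less than $s$, and $j\geq0$, or $j\in\Z$ in the perfect case. By Serre's computation, $H^*(K(\mathbb{F}_q,s);\mathbb{F}_q)$ has the same description over $\mathbb{F}_q$ with $j\in\Z/f$, where $q=2^f$. The restriction maps for varying $q$ are therefore jointly injective.

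So it suffices to treat the $\mathbb{F}_q$-valued functions on a levelwise finite simplicial set $Y$. On $H^*(Y)\otimes\mathbb{F}_q$, the operation $\sq^i$ is the usual square tensored with the identity, and $\Sq^i$ is the usual square tensored with Frobenius. The connecting map is the Bockstein tensored with Frobenius, because $2[a]=\mathsf{V}(a^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
By Theorem \ref{thm:limit}, alternative (1) holds if $x$ supports a differential in the limiting spectral sequence. Otherwise (2) holds.

Let $i>0$, and suppose that $d_2,\dots,d_{i+1}$ vanish on $x$. Then $x$ lifts to the homotopy of $\Tot(W^\bullet\wedge\tau_{\leq i}H^\bullet)$. This is also the iterated totalization of the corresponding bicosimplicial spectrum. Hence the two unit maps $H\to\tau_{\leq i}(H\wedge H)$ agree on $x$.

The composite of $1\wedge\Sq^i$ with the product of $H$ factors through a map $\tau_{\leq i}(H\wedge H)\to\Sigma^iH$. Its restrictions along the two units are $\Sq^i$ and $0$. So $\sq^ix=0$. Lemma \ref{lem:ops} gives $\Sq^ix=0$ in $\mathcal{E}$, which means that $\Sq^ix_n=0$ for large $n$.
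\end{proof}

\section{The differential}

Put $R_{pq}=\xi_{q-p}^{2^p}$ for $0\leq p<q$. We say that $R_{pq}$ \emph{starts} at $p$ and \emph{ends} at $q$. Every monomial in $A_*$ is uniquely a product of distinct $R_{pq}$, and $R_{pq}^2=R_{p+1,q+1}$. Give $R_{pq}$ the \emph{weight} $2(q-p)-1$, and extend additively to these products and to their tensors.

The weight filtration on the cobar complex gives the May spectral sequence \cite[Section 3.2]{Ra}. Its $E_1$-page is the polynomial ring $\F[R_{pq}]$, with differential
\[
\partial R_{pq}=\sum_{p<c<q}R_{pc}R_{cq}.
\]
We need two facts from Tangora's computation \cite{Ta}. First, $D_1$ is detected by $h_2^2h_0(1,2)$, where $h_2=R_{23}$ and $h_0(1,2)=\det(R_{pq})_{0\leq p\leq2<q\leq5}$. Second, May's $d_2$ takes $h_0(1)=R_{02}R_{13}+R_{03}R_{12}$ to $R_{01}R_{23}^2$.

\begin{lem}\label{lem:lead}
The class $\Sq^1D_1$ is represented by a cocycle of weight at most $26$, whose part of weight $26$ represents
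\[
z=R_{05}^2R_{34}^2(R_{24}R_{35}+R_{25}R_{34})
\]
on the May $E_1$-page.
\end{lem}

\begin{proof}
Represent $D_1$ by a cocycle of weight at most 17, whose part of weight 17 is a sum of tensors of single generators $R_{pq}$. We compute $\Sq^1$ by Lemma \ref{lem:ops}. Lift each monomial $\mu$ of the cocycle to its Teichm\"uller representative $[\mu]$. In $W_2$, we have
\[
[a+b]=[a]+[b]+\mathsf{V}(ab),\quad [a]\mathsf{V}(b)=\mathsf{V}(a^2b),\quad \mathsf{V}(a)\mathsf{V}(b)=0,\quad 2[a]=\mathsf{V}(a^2).
\]
Apply each coface $d^i$ to the factors of $\mu$, and expand. We find that $\Sq^1D_1$ is represented by a sum of terms of two kinds. The first kind is the square of a term of $d^i\mu$. The second kind is $\nu^2\lambda\lambda'$. Here $R$ is a factor of $\mu$, the monomials $\lambda$ and $\lambda'$ are distinct terms of $d^iR$, and $\nu$ is a term of $d^i(\mu/R)$.

Squaring preserves weight, so terms of the first kind have weight at most 17. A term of the second kind has weight at most the sum of the weights of $\mu$ and $R$. Equality requires $\lambda$ and $\lambda'$ to be $R\otimes1$ and $1\otimes R$. In internal degree 57, every $R$ has weight at most 9, with equality only for $R_{05}$.

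Thus the part of weight 26 comes from the tensors of weight 17 that contain $R_{05}$. We replace $R_{05}$ by $R_{05}\otimes R_{05}$ and square the other entries. The coefficient of $R_{05}$ in $h_2^2h_0(1,2)$ is $R_{23}^2(R_{13}R_{24}+R_{14}R_{23})$. Raising its indices by one gives the result.
\end{proof}

The \emph{profile} of a monomial is the sequence $\beta$ in which $\beta_i$ counts the factors $R_{pq}$ with $p\leq i<q$. The differential $\partial$ preserves profiles. A monomial of degree $s$ on the $E_1$-page has weight $2\sum\beta_i-s$, and
\[
s\geq\var\beta:=\sum_i\max(\beta_i-\beta_{i-1},0)\geq\max_i\beta_i.
\]
We call the monomial \emph{tight} if $s=\var\beta$. This means that no index is both a start and an end. A nonzero tight cycle is never a boundary. From now on, polynomials are homogeneous in degree and profile, and negative indices are allowed.

\begin{lem}\label{lem:tight}
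Let $f$ be tight of profile $\beta$, with $\beta_{c-1}=\beta_c$. Suppose that the index $c$ does not occur in $\partial f$. Then every $R_{pq}$ with $p<c<q$ occurs in $f$ only with even exponents. In particular, the profile of a nonzero tight cycle has no three consecutive entries $(b,b,b-1)$.
\end{lem}

\begin{proof}
The index $c$ does not occur in $f$. So the coefficient of $R_{pc}R_{cq}$ in $\partial f$ is the partial derivative of $f$ with respect to $R_{pq}$, which must vanish. If also $\beta_{c+1}=\beta_c-1$, then each monomial has exactly one factor ending at $c+1$. That factor starts before $c$, which is impossible.
\end{proof}

A \emph{mismatch at $m$} is a pair $(m-j,m+j)$ with $j\geq1$ and $\beta_{m-j}\not\equiv\beta_{m+j}\pmod2$.

\begin{lem}\label{lem:parity}
Let $f$ be a cycle of degree $s$ and profile $\beta$. If $s=\beta_m$ and there is a mismatch at $m$, then $f=0$. If $s=\beta_m+1$ and there are two mismatches at $m$, then $f$ is a boundary.
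\end{lem}

\begin{proof}
Take indices in a large finite interval. Let $R$ be the strictly upper triangular matrix $(R_{pq})$, so that $\partial R=R^2$. Write $R=R_-+M+R_+$, where the three terms contain the entries with $q\leq m$, with $p\leq m<q$, and with $m<p$. Fix $j$, and put $I=[m-j+1,m]$ and $J=[m+1,m+j]$. The minor $\Delta_j=\det M_{IJ}$ is a cycle.

Let $N$ be the matrix with $(J,I)$ block $M_{IJ}^{-1}$ and zeros elsewhere. We have $\partial M=R_-M+MR_+$ and $\partial N=NR_-+R_+N$. It follows that the polynomial matrix $Y=\Delta_j(MN+NM)$ satisfies $\partial Y=YR+RY$. Also $Y=\Delta_jT+X$, where $T$ is the diagonal projection onto $I\cup J$ and $X$ is strictly upper triangular.

Let $\theta$ be the derivation with $\theta(R)=X$. Then $\partial\theta+\theta\partial$ is the derivation that takes $R$ to $\Delta_j(TR+RT)$. On profile $\beta$, it is multiplication by $(\beta_{m-j}+\beta_{m+j})\Delta_j$. So $\Delta_jf$ is a boundary if $(m-j,m+j)$ is a mismatch.

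Call $s-\beta_m$ the excess. It is nonnegative, and $\partial$ raises it by one. Multiplication by a minor $\Delta_j$ preserves both the excess and the mismatches at $m$. There are no nonzero boundaries of excess 0, which proves the first assertion.

For the second, write $\Delta_jf=\partial g$ and $\Delta_{j'}f=\partial g'$ with $j\neq j'$. The cycle $\Delta_{j'}g+\Delta_jg'$ has excess 0, so it vanishes by the first assertion. The two minors are distinct irreducible polynomials. Hence $\Delta_j$ divides $g$, and $f=\partial(g/\Delta_j)$.
\end{proof}

Now fix $a\geq1$. We will show that $h_0(\Sq^0)^a\Sq^1D_1$ is nonzero. Subtract $a$ from all indices, so that they begin at $-a$. By Lemma \ref{lem:lead}, our class has leading term $R_{-a,1-a}z$. Its profile $\gamma$ is given by
\[
\gamma_{-a}=1,\qquad(\gamma_0,\dots,\gamma_4)=(2,2,3,6,3),
\]
with all other entries zero. Write $\beta\succeq\gamma$ if
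\begin{equation}\label{eq:carry}
\beta_i=\gamma_i+2k_i-k_{i-1}
\end{equation}
for a finitely supported sequence of integers $k_i\geq0$, with $k_i=0$ for $i<-a$. Define $\succeq$ between other profiles in the same way.

\begin{lem}\label{lem:sources}
Suppose that $\beta\succeq\gamma$, and that the homology of $\partial$ is nonzero in degree $6$ and profile $\beta$. Then $a=2$ and
\[
(\beta_{-2},\dots,\beta_4)=(1,2,5,4,5,4,3).
\]
\end{lem}

\begin{proof}
Since the $\beta_i$ are nonnegative, $k_i=0$ for $i\geq4$. Thus $\beta_4\leq3$ and $\beta_i=0$ for $i\geq5$. Also $\beta_{-a}$ is odd, $\var\beta\leq6$, and
\begin{equation}\label{eq:degree}
\sum_i2^i\beta_i=114+2^{-a}.
\end{equation}

Suppose first that $\beta_m=6$ for some $m$. Then our cycle is tight, and $\beta$ rises weakly up to $m$ and falls weakly afterward. By Lemma \ref{lem:parity}, there are no mismatches at $m$. So $\beta_{2m+a}$ is the last odd entry, and $m<2m+a\leq4$. In particular, $m\leq1$. An odd number of factors start at $-a$, and an odd number end at $2m+a+1$. By Lemma \ref{lem:tight}, $\beta$ is strictly increasing on $[-a,m]$ and strictly decreasing on $[m,2m+a+1]$.

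If $\beta_4\leq2$, then $\beta_2\leq5$ and $\beta_3\leq4$, so the sum in \eqref{eq:degree} is less than 108. If $\beta_4=3$, then $m=1$, $a=2$, $(\beta_1,\dots,\beta_4)=(6,5,4,3)$, and $\beta_0\geq3$. The sum is then at least 115. Both cases are impossible.

So all $\beta_i\leq5$. Induction on \eqref{eq:carry} gives
\begin{equation}\label{eq:max}
k_p<\max_{i\leq p}\beta_i\qquad\text{for $-a\leq p<0$.}
\end{equation}
It follows in turn that $k_{-1}\leq4$, $k_0\leq3$, $k_1\leq3$, and $k_2\leq2$. The bound $\beta_3\leq5$ then gives $k_3=0$ and $k_2\geq1$. Thus
\[
(\beta_0,\dots,\beta_4)=(2+2k_0-k_{-1},\ 2+2k_1-k_0,\ 3+2k_2-k_1,\ 6-k_2,\ 3).
\]
By Lemma \ref{lem:parity}, there is at most one mismatch at any $m$ with $\beta_m=5$. There are three cases.

\emph{Case 1: $k_2=1$.} The pair $(-a,6+a)$ is a mismatch at 3. So $\beta_2$ is odd, and $\beta_1$ and $\beta_0$ are even. If $k_1=0$, then $\beta_2=5$, with mismatches $(1,3)$ and $(0,4)$. So $k_1=2$, $k_0=2$, and $(\beta_1,\beta_2,\beta_3)=(4,3,5)$. The cycle is then tight, and $\beta_i\leq4$ for $i\leq1$. By \eqref{eq:max}, $k_{-1}<4$, which forces $\beta_0=4$. The entries $(4,4,3)$ contradict Lemma \ref{lem:tight}.

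\emph{Case 2: $k_2=2$ and $k_1=3$.} Here $k_0=3$ and $(\beta_1,\dots,\beta_4)=(5,4,4,3)$. By Lemma \ref{lem:tight}, the cycle is not tight, so $\var\beta=5$. If $\beta_0<5$, then $k_{-1}=4$, and \eqref{eq:max} gives an earlier entry equal to 5. That would make $\var\beta\geq6$. So $\beta_0=5$, and $(0,2)$ is the only mismatch at 1. Hence $\beta_{-1}$ is even and $\beta_{-2}$ is odd. This gives two mismatches at 0.

\emph{Case 3: $k_2=2$ and $k_1=2$.} Here $\beta_2=5$, and $(-a,4+a)$ is a mismatch at 2. So $\beta_1$ is even, $\beta_0$ is odd, and $\beta_i$ is even for $-a<i<0$. It follows that $k_0=2$, $\beta_1=4$, and $k_{-1}\in\{1,3\}$.

If $k_{-1}=3$, then $a\geq2$ and $\beta_0=3$. By \eqref{eq:max}, an earlier entry is at least 4. So the cycle is tight, and up to index 0 the profile rises weakly to 4 and then falls weakly to 3. Hence $\beta_{-1}=4$ and $k_{-2}=2$. Applying \eqref{eq:max} again gives $\beta_{-2}\in\{3,4\}$. If $a=2$, then \eqref{eq:carry} gives $\beta_{-2}=5$, which is impossible. If $a>2$, then $\beta_{-2}=4$, which contradicts Lemma \ref{lem:tight}.

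So $k_{-1}=1$ and $\beta_0=5$. Since $\var\beta\leq6$, the profile rises weakly up to index 0, and it is positive on $[-a,0]$. If $a=1$, then $(-1,1)$ and $(-2,2)$ are mismatches at 0. So $a\geq2$, and $\beta_{-1}=2-k_{-2}$ is positive and even. Thus $k_{-2}=0$. Finally, $\beta_{-2}=\gamma_{-2}-k_{-3}$ is positive, so $a=2$ and $\beta$ is as stated.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D1}]
Put $a=n-1$. By \eqref{eq:bruner}, it suffices to show that $h_0(\Sq^0)^a\Sq^1D_1\neq0$.

The coproduct of a generator preserves its profile, and the relation $R_{pq}^2=R_{p+1,q+1}$ lowers profiles in the order $\succeq$. So the tensors with profile $\beta\not\succeq\gamma$ span a subcomplex of the cobar complex. Let $\bar C$ be the quotient. The weight spectral sequence of $\bar C$ has $E_1$-page spanned by the monomials with profile $\beta\succeq\gamma$. We show that $R_{-a,1-a}z$ is not hit in this spectral sequence.

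First, it is not $\partial f$ for any $f$. If $a\geq2$, then $\var\gamma=7$, so there are no monomials of degree 6 and profile $\gamma$. If $a=1$, then $f$ is tight, $\gamma_0=\gamma_1$, and the index 1 does not occur in $\partial f$. The unique factor starting at $-1$ must end at 4 or 5, contrary to Lemma \ref{lem:tight}.

By Lemma \ref{lem:sources}, a longer differential is possible only when $a=2$, and its source must have the profile given there. Let $f$ be a nonzero cycle of degree 6 with that profile. Its monomials have starts $-2,-1,0,0,0,2$ and ends $1,3,4,5,5,5$. Write $f=\sum_qR_{-2,q}f_q$. The equation $\partial f=0$ gives $\sum_qR_{cq}f_q=0$ for $c\in\{-1,0,2\}$, where $R_{21}=0$. The maximal minors of this $3\times4$ system have no common factor. By Cramer's rule and a count of profiles,
\[
f=\Delta R_{05}^2,\qquad\Delta=\det(R_{pq})_{p\in\{-2,-1,0,2\},\ q\in\{1,3,4,5\}}.
\]

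It remains to show that $f$ supports a shorter differential. The next differential after $\partial$ is May's $d_2$, which lowers weight by 3. It is a sum of derivations $\delta_c$, where $\delta_c$ lowers $\beta_c$ by 2 and raises $\beta_{c+1}$ by 1. Only the relation $R_{c,c+1}^2=R_{c+1,c+2}$ changes profiles in this way. So we may compute $\delta_2$ in the Hopf algebra in which $R_{23}^2=R_{34}$ and all other generators square to zero.

That Hopf algebra has a quotient in which $R_{pq}=0$ unless $p$ and $q$ lie in the same one of the sets $\{-2,5\}$, $\{0,1\}$, and $\{-1,2,3,4\}$. The image of $\Delta$ is
\[
R_{-2,5}R_{01}(R_{-1,3}R_{24}+R_{-1,4}R_{23}).
\]
After relabeling, the last factor is $h_0(1)$. So $\delta_2\Delta$ maps to $R_{-2,5}R_{01}R_{-1,2}R_{34}^2$, which is nonzero in homology because it is tight.

We have $\delta_2(R_{05}^2)=0$, since no monomial of degree 3 has profile $(2,2,0,3,2)$. Hence $\delta_2f=R_{05}^2\delta_2\Delta$ is a nonzero tight cycle. Its profile $(1,2,5,4,3,5,3)$ is strictly greater than $\gamma$. Thus $f$ supports a nonzero differential in the spectral sequence of $\bar C$ before it can reach $R_{-2,-1}z$.

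Our class is therefore nonzero in the cohomology of $\bar C$, and so it is nonzero in $\Ext$.
\end{proof}

\begin{rem}
The class $D_1(1)$ in the 109-stem is a $d_2$-cycle by \eqref{eq:bruner}, because $57$ is odd. It is the only member of the family whose fate is not decided by \cite{IX} and Theorem \ref{thm:D1}.
\end{rem}

\end{document}
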